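\documentclass[10pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cM}{\mathcal M}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\diag}{diag}

\title{H\"older continuity for Hamilton-Jacobi equations with subquadratic growth in the gradient and degenerate diffusion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove interior H\"older estimates for time-dependent Hamilton-Jacobi equations with rough coefficients, growth of order $1<p\le 2$ in the gradient, and degenerate diffusion. The diffusion may be fully nonlinear and have measurable coefficients. Only its degeneracy has to vary slowly, at a rate which we show to be optimal. For arbitrary bounded diffusions, the estimate is true in dimension one and false in every higher dimension. This settles a question of Cardaliaguet and Silvestre. The proof couples the Krylov-Safonov theory with the coercivity of the Hamiltonian through a descent along a rapidly decreasing sequence of scales.
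\end{abstract}

\section{Introduction}

This paper concerns the interior regularity of solutions to
\begin{equation}\label{eq:HJ}
u_t+H(x,t,Du,D^2u)=0,\qquad x\in\R^d,
\end{equation}
when $H$ has no regularity in $(x,t)$. Two classical mechanisms give a H\"older estimate in this situation. One is uniform ellipticity, through the theorem of Krylov and Safonov \cite{KS}. The other is coercivity of order $p>1$ in the gradient. When $p>2$, coercivity prevails over any bounded degenerate diffusion \cite{CC,CR,CS}. Cardaliaguet and Silvestre \cite{CS} asked what happens with degenerate diffusion when $1<p\le2$. In this range the diffusion is no longer a perturbation. It dominates at small scales in the directions where it acts, while only coercivity is available in the other directions. Our purpose is to show that the two mechanisms can be combined.

We state three theorems. Throughout, $A\geq1$, and solutions are bounded continuous functions in $B_1\times(0,1]$ which satisfy the equation, or the inequalities, in the viscosity sense. The first theorem covers the usual form of a degenerate diffusion. Let $M^\pm$ be the Pucci extremal operators with ellipticity constants $1/A$ and $A$.

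\begin{thm}\label{t:1}
Let $1<p\le2$ and let $u$ solve \eqref{eq:HJ}, where
\[
\frac1A|Du|^p-M^+(\sigma^TD^2u\,\sigma)-A\le H(x,t,Du,D^2u)\le A|Du|^p-M^-(\sigma^TD^2u\,\sigma)+A .
\]
Here $\sigma(x,t)$ is a $d\times n$ matrix such that $|\sigma|\le A$ and
\[
|\sigma(x,t)-\sigma(x',t')|\le A\big(|x-x'|+|t-t'|^{1/2}\big)^\theta\qquad\text{for some }\theta>\frac2p-1 .
\]
Then $u\in C^\alpha(B_{1/2}\times[1/2,1])$. The exponent $\alpha>0$ and the norm depend only on $d$, $p$, $A$, $\theta$ and $\|u\|_{L^\infty}$.
\end{thm}

The value $\theta=1$ is admissible for every $p$. No nondegeneracy, constant rank or bracket condition is imposed on $\sigma$. The diffusion matrix can be $\sigma b\sigma^T$, with $b(x,t)$ uniformly elliptic and merely measurable. To our knowledge the result is new even for constant $\sigma$. For example, $\sigma=\sqrt\eps\,I$ gives an estimate for
\[
u_t-\eps\, b_{ij}(x,t)u_{ij}+H(x,t,Du)=0
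\]
which is independent of $\eps\in[0,1]$.

The second theorem isolates the property of the diffusion that is responsible for the estimate. For a symmetric matrix $G\geq0$, let $E[G]$ be the ellipsoid $G^{1/2}\overline B_1$. Suppose that to each point $(x,t)$ we attach a nonempty compact set $\cA(x,t)$ of symmetric nonnegative matrices. We say that $\cA$ is \emph{slowly varying} with exponent $\gamma$ and constant $K\geq1$ if
\begin{equation}\label{e:slow}
a'\le K(a+\tau^\gamma I)\qquad\text{and}\qquad a\le K(a'+\tau^\gamma I)
\end{equation}
whenever $a\in\cA(x,t)$, $a'\in\cA(x',t')$, $0<\tau\le1$ and
\begin{equation}\label{e:near}
0\le t-t'\le\tau,\qquad x'-x\in E[\tau a+\tau^{2/p}I].
\end{equation}
This ellipsoid is the region which the diffusion and the gradient term together explore in time $\tau$. The name is borrowed from H\"ormander's slowly varying metrics. Condition \eqref{e:slow} does not imply any continuity of the coefficients. We consider the inequalities
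\begin{align}
u_t+\frac1A|Du|^p-\max_{a\in\cA(x,t)}\big\{\tr(aD^2u)+A\,aDu\cdot Du\big\}&\le\eps,\label{e:sub}\\
u_t+A|Du|^p-\min_{a\in\cA(x,t)}\big\{\tr(aD^2u)-A\,aDu\cdot Du\big\}&\ge-\eps.\label{e:super}
\end{align}

\begin{thm}\label{t:2}
Let $1<p\le2$. Let $u$ satisfy \eqref{e:sub} and \eqref{e:super} with $\eps=A$, where $\cA$ consists of matrices $0\le a\le AI$ and is slowly varying with exponent $\gamma$ and constant $K$.
\begin{enumerate}
\item[(i)] If $\gamma>2/p-1$, then $u\in C^\alpha(B_{1/2}\times[1/2,1])$, with exponent and norm depending only on $d$, $p$, $A$, $K$, $\gamma$ and $\|u\|_{L^\infty}$.
\item[(ii)] If $\gamma=2/p-1$ and $d\geq2$, there is in general no modulus of continuity depending only on these quantities. This is so even for stationary $C^2$ solutions of $u_t-\tr(a(x)D^2u)+|Du|^p=0$.
\end{enumerate}
\end{thm}

Every bounded family is slowly varying with exponent $0$, and $0>2/p-1$ exactly when $p>2$. Thus, together with \cite{CS}, Theorem \ref{t:2} shows that the criterion $\gamma>2/p-1$ is sufficient for all $p>1$. Because of the terms $aDu\cdot Du$, coercivity is only required in the directions where the diffusion degenerates. In particular the statement includes uniformly parabolic equations with quadratic growth, as well as first order coercive equations.

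The third theorem answers the question of \cite{CS} in the class considered there. Let $m^+(X)$ be the positive part of the largest eigenvalue of $X$, and let $m^-(X)=-m^+(-X)$.

\begin{thm}\label{t:3}
Let $1<p\le2$ and let $u$ solve \eqref{eq:HJ}, where
\[
\frac1A|Du|^p-Am^+(D^2u)-A\le H(x,t,Du,D^2u)\le A|Du|^p-Am^-(D^2u)+A .
\]
If $d=1$, then $u\in C^\alpha(B_{1/2}\times[1/2,1])$, with exponent and norm depending only on $p$, $A$ and $\|u\|_{L^\infty}$. If $d\geq2$, there is in general no modulus of continuity depending only on $d$ and these quantities.
\end{thm}

A second question in \cite{CS} is whether their estimate with a right-hand side in $L^m$ extends from $C^1$ diffusion matrices to the operator $m^+$. Proposition \ref{p:Lm} shows that it does not, and that it already fails for $C^\beta$ matrices with any $\beta<1$.

Estimates which are independent of the regularity of a coercive Hamiltonian were obtained by control methods in \cite{C,CC,CR}, by barriers in \cite{CS}, and by De Giorgi's method in \cite{CV,SV}. They were recently extended to non-coercive Hamiltonians of linear control systems in \cite{GM}. In these works the diffusion is either absent or of lower order at small scales. For $p\le2$ and degenerate diffusion, the estimates that we know of, such as those of \cite{CDLP,AT}, need some regularity in $x$ of both the Hamiltonian and the diffusion. In a different direction, Harnack and Aleksandrov estimates have been proved for kinetic equations with measurable coefficients \cite{HZ,LMM}. There the missing directions are recovered from the transport term, and no coercivity is involved.

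As in \cite{CS}, we iterate an improvement of oscillation. The argument of \cite{CS} rests on the fact that a small value of $u$ at one point forces $u$ to be small later. A diffusion does not see points, and the Krylov-Safonov theory replaces them by sets of positive measure. In our situation neither kind of information is adequate alone. Write $x=(y,z)$, where $y$ stands for the diffusive directions. Roughly, $\min_zu$ is a supersolution and $\max_zu$ is a subsolution of uniformly parabolic equations in $(y,t)$. The difficulty is that these two functions need not be close.

We compare them near a point where $u$ is within $h$ of its local minimum. The weak Harnack inequality shows that, above most points $(y,t)$, there is a point of the same kind at a smaller scale, with $h$ replaced by $h^{1+\nu}$. If $u$ rises little around these new points, then $\max_z u$ is close to $\min_zu$ for most $(y,t)$. The local maximum principle and the coercivity then show that $u$ rises little around the original point. The errors made in the successive steps are summable, and the descent is closed by the qualitative continuity of $u$. The splitting $x=(y,z)$ is chosen anew at every step.

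Section \ref{s:prelim} deals with scaling and with the facts that we need about uniformly parabolic equations. Theorems \ref{t:1} and \ref{t:2}(i) are proved in Section \ref{s:main}. Section \ref{s:1d} treats dimension one and does not use Section \ref{s:main}. The counterexamples are in Section \ref{s:ex}.

\section{Preliminaries}\label{s:prelim}

Unless stated otherwise, $1<p\le2$, so that $p'=p/(p-1)\geq2$. A constant is \emph{universal} if it depends only on $d,p,A,K,\gamma$. Comparing support functions, we have $E[G]\subset E[G']$ when $G\le G'$, and $E[G+G']\subset E[G]+E[G']$.

\subsection{Scaling}\label{s:scaling}

Let $\gamma>2/p-1$. Decreasing $\gamma$ if necessary, we assume that
\[
\kappa:=1+\gamma-2/p\in(0,1].
\]
We call a continuous function an \emph{$\eps$-solution} in a cylinder if it satisfies \eqref{e:sub} and \eqref{e:super} in the interior, for a family $\cA$ which satisfies \eqref{e:slow} in that cylinder with $\eps\tau^\gamma$ in place of $\tau^\gamma$. No upper bound on $\cA$ is part of this definition. The function in Theorem \ref{t:2} is an $A$-solution.

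For each $P=(x,t)$ we fix a matrix $a_P\in\cA(P)$, and for $\tau,L\in(0,1]$ we set
\[
\cC(P,\tau,L)=\big(x+E[\tau a_P+L^2\tau^{2/p}I]\big)\times[t-\tau,t],\qquad \cC(P,\tau)=\cC(P,\tau,1).
\]
Given $P_0=(x_0,t_0)$ and $\tau,\Theta\in(0,1]$, let $\ell=\Theta^{1/p'}\tau^{1/p}$ and
\begin{equation}\label{e:scale}
\tilde u(x,t)=\Theta^{-1}u(x_0+\ell x,t_0+\tau t),\qquad \tilde\cA(x,t)=\tau\ell^{-2}\cA(x_0+\ell x,t_0+\tau t).
\end{equation}
The matrices $a_P$ are rescaled in the same way. The cylinder $\cC(P_0,\tau,\Theta^{1/p'})$ becomes $\cC(0,1)$.

The terms $|Du|^p$ keep their coefficients, the terms $aDu\cdot Du$ gain a factor $\Theta\le1$, and the right-hand sides are multiplied by $\tau/\Theta$. Since $\ell\le\tau^{1/p}$, two points which satisfy \eqref{e:near} at scale $\tilde\tau$ in the new variables satisfy it at scale $\tau\tilde\tau$ in the old ones. The error term in \eqref{e:slow} is therefore multiplied by $\tau^{1+\gamma}\ell^{-2}=\tau^\kappa\Theta^{-2/p'}$. We conclude that
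\begin{equation}\label{e:eps}
u\text{ is an $\eps$-solution}\quad\Longrightarrow\quad\tilde u\text{ is an $(\eps\tau^\kappa/\Theta)$-solution}.
\end{equation}

In the unit cylinder we write $\cC(0,1)=E_0\times[-1,0]$, where $E_0=E[a_0+I]$. For an $\eps$-solution there with $\eps\le1$, condition \eqref{e:slow} at scale one gives
\begin{equation}\label{e:compare}
K^{-1}a_0-\eps I\le a\le K(a_0+\eps I)\qquad\text{for all }a\in\cA(P),\ P\in\cC(0,1).
\end{equation}
Consequently, for such $P$ and for $\tau\le1$,
\begin{equation}\label{e:engulf}
\frac{\tau^{1/p}}{\sqrt{2K}}\,E_0\subset E[\tau a_P+\tau^{2/p}I]\subset\sqrt{2K\tau}\,E_0 .
\end{equation}

\subsection{Uniformly parabolic equations}

Let $1\le k\le d$ and let $\cM^\pm$ be the Pucci operators in $\R^k$ with ellipticity constants $1/K$ and $8K$. We write $Q_r(y,t)=\overline B_r(y)\times[t-r^2,t]$ and $Q_r=Q_r(0,0)$. In this subsection a supersolution is a continuous function with $g_t-\cM^-(D^2g)\geq0$ in the viscosity sense, and a subsolution is one with $g_t-\cM^+(D^2g)\le0$.

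We quote two results of the Krylov-Safonov theory \cite{KS}; see \cite{W,IS} for viscosity solutions. The \emph{weak Harnack inequality} says that there are universal constants $q\in(0,1)$ and $C$ such that every nonnegative supersolution in $Q_{4r}(y,t)$ satisfies
\begin{equation}\label{e:WH}
\frac1{|Q_r|}\int_{Q_r(y,t-2r^2)}g^q\le C\min_{Q_r(y,t)}g^q .
\end{equation}
The \emph{local maximum principle} says that every subsolution in $Q_{1/2}$ satisfies
\begin{equation}\label{e:LMP}
\max_{Q_{1/4}}g\le C\int_{Q_{1/2}}g^+ .
\end{equation}
We need two consequences of \eqref{e:WH}. The first one is a measure estimate with no time lag.

\begin{lemma}\label{l:A}
If $g\geq0$ is a supersolution in $Q_1$ and $g(0,0)\le\delta\le1/2$, then
\[
|\{g>1/4\}\cap Q_{1/2}|\le C|\log\delta|^{-1/2}.
\]
\end{lemma}

\begin{proof}
Let $m>0$ be this measure and let $r=c_1m$, with $c_1$ a small dimensional constant. The part of the set which lies in $\{t\le-20r\}$ has measure at least $m/2$. By averaging, it fills a fraction at least $cm$ of some cylinder $Q_r(y_0,t_0)$ with $|y_0|\le1/2+r$ and $-1/4\le t_0\le-19r$. By \eqref{e:WH}, $g\geq cm^{1/q}$ in $Q_r(y_0,t_0+2r^2)$.

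It also follows from \eqref{e:WH} that
\[
\min_{Q_r(y',t')}g\geq c\min_{Q_r(y,t)}g\qquad\text{if }|y'-y|\le r,\quad \tfrac32r^2\le t'-t\le\tfrac52r^2,
\]
because $Q_r(y,t)$ fills a fixed fraction of $Q_r(y',t'-2r^2)$. We can go from $(y_0,t_0+2r^2)$ to $(0,0)$ along a segment in at most $r^{-2}$ such steps. Hence $\delta\geq cm^{1/q}c^{r^{-2}}\geq\exp(-C/m^2)$.
\end{proof}

The second one says that a supersolution is H\"older continuous from below at most points. It is a weak form of the $W^{2,\eps}$ estimate of Lin \cite{L} and of its parabolic version in \cite{W}, and it has a short direct proof.

\begin{lemma}\label{l:B}
There is a universal $\beta\in(0,1)$ with the following property. Let $0\le g\le2$ be a supersolution in $Q_1$ and let $g_r(P)=\min_{Q_r(P)}g$. Then
\[
|\{g-g_r>r^\beta\}\cap Q_{1/2}|\le Cr^\beta\qquad\text{for }0<r\le1/4 .
\]
\end{lemma}

\begin{proof}
Let $J(r)=\int_{Q_{1/2}}(g-g_r)^q$. Take $r\le1/16$ and set $e=g-g_r\geq0$ and $b=g_r-g_{4r}\geq0$. If $P=(y,t)\in Q_{1/2}$ and $P'\in Q_r(y,t-2r^2)$, then $Q_r(P')\subset Q_{4r}(P)$, so that $e(P')\le g(P')-g_{4r}(P)$. Applying \eqref{e:WH} to $g-g_{4r}(P)$, we find
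\[
\frac1{|Q_r|}\int_{Q_r(y,t-2r^2)}e^q\le C\,b(P)^q .
\]
We integrate in $P\in Q_{1/2}$. Outside a boundary layer of measure $Cr$, every point of $Q_{1/2}$ has weight one on the left. Thus $J(r)\le C\int_{Q_{1/2}}b^q+Cr$.

For any $\eta>0$ we have $b^q\le\eta e^q+C_\eta\big((e+b)^q-e^q\big)$, as one sees by distinguishing the cases $b^q\le\eta e^q$ and $b^q>\eta e^q$. With $\eta$ small this gives
\[
J(r)\le\tfrac12J(r)+C\big(J(4r)-J(r)\big)+Cr .
\]
So $J(r)\le\vartheta J(4r)+Cr$ for a universal $\vartheta<1$. By iteration $J(r)\le Cr^{2\beta}$ for some $\beta\in(0,1)$, and Chebyshev's inequality concludes the proof.
\end{proof}

\section{Equations with slowly varying diffusion}\label{s:main}

Theorems \ref{t:1} and \ref{t:2}(i) will be deduced from the next statement.

\begin{thm}\label{t:main}
Let $u$ be as in Theorem \ref{t:2}, with $\gamma>2/p-1$ and $\osc u\le1$. There are universal constants $\alpha\in(0,1]$ and $C$ such that
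\[
|u(x,t)-u(x',t')|\le C\Big[|x-x'|^\alpha+|t-t'|^{\frac{\alpha}{p-\alpha(p-1)}}\Big]\qquad\text{in }B_{1/2}\times[1/2,1].
\]
\end{thm}

With $\beta$ from Lemma \ref{l:B}, we fix the exponents
\[
\mu=\frac1{4p'},\qquad\nu=\frac{\beta\kappa\mu}{10},
\]
and we set $L(h)=h^{1/p'-3\nu}$ for $0<h<1$. We say that $P=(x,t)$ is an \emph{$(h,\tau)$-minimum} of $u$ if $\cC(P,\tau)$ is contained in the domain of $u$ and
\[
u\geq u(P)-h\qquad\text{in the thin cylinder }\cC(P,\tau,L(h)).
\]
The \emph{rise} of $u$ at such a point is
\[
R(P,\tau,h)=\max\big\{u(x+h^\mu\xi,t)-u(x,t):\ \xi\in E[\tau a_P+\tau^{2/p}I]\big\}\geq0 .
\]
Both notions are invariant under \eqref{e:scale} with $\Theta=1$. In the degenerate directions, the rise is measured over a distance $h^\mu\tau^{1/p}$, which is much larger than the width $L(h)\tau^{1/p}$ of the thin cylinder. This margin makes the descent possible.

The following lemma is one step of the descent. It is essential that the coefficient of $R'$ is one.

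\begin{lemma}\label{l:step}
There are universal constants $h_0$ and $C$ with the following property. Let $h\le h_0$, let $0\le u\le1$ be an $h$-solution in $\cC(0,1)$, and assume that the origin is an $(h,1)$-minimum. Put $h'=h^{1+\nu}$ and $\tau'=h^\mu$. Let $R'$ be the supremum of $R(P',\tau',h')$ over all $(h',\tau')$-minima $P'$, with $R'=0$ if there are none. Then
\[
R(0,1,h)\le R'+C|\log h|^{-1/2}.
\]
\end{lemma}

\begin{proof}
We take $h_0$ small without further mention, and we use the abbreviations
\[
\delta=h^\nu,\qquad\eta=h/\delta,\qquad S=h^{1/p'-2\nu},\qquad L=L(h)=S/\delta,\qquad\rho=h^{\mu/4}.
\]
Since $p'\geq2$, they satisfy
\begin{equation}\label{e:small}
\eta\le\delta,\qquad h\le\delta^4S^2,\qquad\eta^{p-1}S^{-p}=\delta^{p+1}\le\delta .
\end{equation}

\emph{Step 1: coordinates.} After a rotation, $a_0=\diag(s_1^2,\dots,s_d^2)$ with $s_1\geq\dots\geq s_d\geq0$. Let $k$ be the number of indices with $s_i\geq S$. We write
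\[
x=T(y,z),\qquad (y,z)\in\R^k\times\R^{d-k},\qquad T=\tfrac12\diag(s_1,\dots,s_k,L,\dots,L).
\]
If $|y|\le1$ and $|z|\le1$, then
\begin{equation}\label{e:tube}
T(y,z)\in2^{-1/2}E[a_0+L^2I]\subset2^{-1/2}E_0 .
\end{equation}
Let $a\in\cA(P)$ with $P\in\cC(0,1)$, and let $\hat a=T^{-1}aT^{-1}$. By \eqref{e:compare} and \eqref{e:small}, the diagonal blocks of $\hat a$ satisfy
\[
K^{-1}I\le\hat a_{yy}\le8KI,\qquad0\le\hat a_{zz}\le8K\delta^2I .
\]
Let $\phi(y,t)$ be smooth and regard $\Psi=\phi(y,t)\pm|z|^2$ as a function of $(x,t)$. It has no mixed derivatives in $y$ and $z$. So, for $|z|\le1$,
\begin{equation}\label{e:test}
\begin{gathered}
\cM^-(D^2\phi)-C\delta^2\le\tr(aD_x^2\Psi)\le\cM^+(D^2\phi)+C\delta^2,\\
aD_x\Psi\cdot D_x\Psi\le C(|D\phi|^2+\delta^2),\qquad|D_x\Psi|\le CS^{-1}(|D\phi|+1).
\end{gathered}
\end{equation}
If $k=0$, the functions of $(y,t)$ defined below depend on $t$ alone. We then regard them as constant in a dummy variable $y\in\R$, and nothing else changes.

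\emph{Step 2: the supersolution.} For $(y,t)\in Q_1$ let
\[
w(y,t)=\min\Big\{1,\ \min_{|z|\le1}\Big[\frac{u(T(y,z),t)-u(0)+h}{\eta}+|z|^2\Big]\Big\}.
\]
The fraction is nonnegative, by \eqref{e:tube} and because the origin is an $(h,1)$-minimum. Thus $0\le w\le1$, and also $w(0,0)\le\delta$.

Suppose that $\phi$ touches $w$ from below at an interior point where $w<1$. The minimum in $z$ is then attained at some $|z|<1$, and $u(0)-h+\eta(\phi-|z|^2)$ touches $u$ from below at the corresponding point. We apply \eqref{e:super}, divide by $\eta$, and use \eqref{e:small}, \eqref{e:test} and $p\le2$. We obtain
\[
\phi_t-\cM^-(D^2\phi)\geq-C\delta(1+|D\phi|^2).
\]
At a contact point where $w=1$ this is also true, since $\phi$ has a local maximum there. As $C\delta\le1/K$, it follows that
\[
g=1-e^{-w}+C_1\delta(1+t)
\]
satisfies $g_t-\cM^-(D^2g)\geq0$ in $Q_1$, for a universal $C_1$. Moreover $0\le g\le2$ and $g(0,0)\le C\delta$.

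Let $\mathcal G$ be the set of points of $Q_{1/2}$ at which $g\le1/4$ and $g-g_\rho\le\rho^\beta$. By Lemmas \ref{l:A} and \ref{l:B},
\begin{equation}\label{e:bad}
|Q_{1/2}\setminus\mathcal G|\le C|\log h|^{-1/2}.
\end{equation}
For $(y',t')\in\mathcal G$ we have, in terms of $w$,
\begin{equation}\label{e:good}
w(y',t')<1/2,\qquad w\geq w(y',t')-3\rho^\beta\quad\text{in }Q_\rho(y',t').
\end{equation}

\emph{Step 3: minima at the next scale.} Let $(y',t')\in\mathcal G$, let $z'$ attain the minimum in the definition of $w(y',t')$, and put $P'=(T(y',z'),t')$. By \eqref{e:good}, $|z'|^2<1/2$ and $u(P')\le u(0)+\eta$. We claim that $P'$ is an $(h',\tau')$-minimum.

First, $\cC(P',\tau')\subset\cC(0,1)$ by \eqref{e:tube} and \eqref{e:engulf}. Next, using \eqref{e:compare}, $L(h')\le L$, and $L\le s_i/\delta$ for $i\le k$, we get
\[
\tau'a_{P'}+L(h')^2(\tau')^{2/p}I\le\tau'\big(K(a_0+hI)+L^2I\big)\le C\tau'\delta^{-2}T^2 .
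\]
Since $\nu<\mu/4$, we have $\sqrt{C\tau'}/\delta\le\rho$. So every point $P''=(T(y'',z''),t'')$ of $\cC(P',\tau',L(h'))$ satisfies $(y'',t'')\in Q_\rho(y',t')$ and $|z''-z'|\le\rho$. In particular $|z''|<1$. By \eqref{e:good},
\begin{align*}
\frac{u(P'')-u(0)+h}{\eta}&\geq w(y'',t'')-|z''|^2\\
&\geq w(y',t')-|z'|^2-5\rho^\beta=\frac{u(P')-u(0)+h}{\eta}-5\rho^\beta .
\end{align*}
Since $\beta\mu/4>2\nu$, we have $5\eta\rho^\beta\le\eta\delta^2=h'$. This proves the claim.

The rise at $P'$ controls $u(\cdot,t')$ in a Euclidean ball of radius $(h')^\mu(\tau')^{1/p}$. This radius is at least $L$, because
\[
\mu(1+\nu)+\mu/p\le2\mu+\nu\le4\mu-3\nu=1/p'-3\nu .
\]
The ball therefore contains $T(y',z)$ for every $|z|\le1$. We have shown that
\begin{equation}\label{e:fibre}
u(T(y,z),t)\le M:=u(0)+\eta+R'\qquad\text{for all }(y,t)\in\mathcal G\text{ and }|z|\le1 .
\end{equation}

\emph{Step 4: the subsolution.} Fix $\xi\in E_0$. Since $E_0\subset E[a_0]+\overline B_1$, and $s_i<1$ for $i>k$, we can write
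\[
h^\mu\xi=T(y_0,0)+\xi_0,\qquad|y_0|\le2h^\mu,\quad|\xi_0|\le2h^\mu .
\]
Let $\chi:\R\to[0,1]$ be a fixed smooth function with $\chi(0)=1$ and $\chi=0$ on $(-\infty,-1]$. Let $\zeta(t)=\chi(h^{-\mu/2}t)\,\xi_0$, so that $|\zeta'|\le Ch^{\mu/2}\le C\delta$. For $(y,t)\in Q_1$ define
\[
v(y,t)=\max\Big\{0,\ \max_{|z|\le1}\big[u(T(y,z)+\zeta(t),t)-M-|z|^2\big]\Big\}.
\]
By \eqref{e:tube}, the points $T(y,z)+\zeta(t)$ lie in the interior of $E_0$. We have $0\le v\le1$. By \eqref{e:fibre}, $v=0$ on $\mathcal G\cap\{t\le-h^{\mu/2}\}$.

Suppose that $\phi$ touches $v$ from above at an interior point where $v>0$. Since $u-M\le1$, the maximum in $z$ is attained at some $|z|<1$. With $\Psi=\phi+|z|^2$, the function $M+\Psi(x-\zeta(t),t)$ touches $u$ from above. Its time derivative is $\phi_t-\zeta'\cdot D_x\Psi$. Here we use the coercivity: by Young's inequality,
\[
-\zeta'\cdot D_x\Psi+\frac1A|D_x\Psi|^p\geq-C|\zeta'|^{p'}\geq-C\delta .
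\]
So \eqref{e:sub} and \eqref{e:test} give
\[
\phi_t-\cM^+(D^2\phi)\le C_2(|D\phi|^2+\delta).
\]
The same holds at a contact point where $v=0$, since $\phi$ then has a local minimum. It follows that
\[
V=e^{KC_2v}-1-C_3\delta(1+t)
\]
satisfies $V_t-\cM^+(D^2V)\le0$ in $Q_1$, for a universal $C_3$. This function is universally bounded, and $V\le0$ wherever $v=0$. By \eqref{e:LMP} and \eqref{e:bad},
\[
\max_{Q_{1/4}}v\le C\big(|\log h|^{-1/2}+h^{\mu/2}+\delta\big)\le C|\log h|^{-1/2}.
\]
Finally we evaluate $v$ at $(y_0,0)$ and take $z=0$ in its definition:
\[
u(h^\mu\xi,0)\le M+v(y_0,0)\le u(0)+R'+C|\log h|^{-1/2}.
\]
Since $\xi\in E_0$ was arbitrary, the lemma follows.
\end{proof}

We now run the descent. The outcome replaces the comparison with an explicit supersolution in \cite{CS}: if $u$ is almost minimal at one point, then it is almost minimal around that point.

\begin{prop}\label{p:rise}
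Under the assumptions of Lemma \ref{l:step}, $R(0,1,h)\le C|\log h|^{-1/2}$.
\end{prop}

\begin{proof}
Define $h_1=h$, $\tau_1=1$, $h_{j+1}=h_j^{1+\nu}$ and $\tau_{j+1}=h_j^\mu\tau_j$. Since $\mu\kappa\geq\nu$, we see by induction that $h\tau_j^\kappa\le h_j$. Let $R_j$ be the supremum of $R(P,\tau_j,h_j)$ over all $(h_j,\tau_j)$-minima of $u$ in $\cC(0,1)$, or zero if there are none.

At any such minimum we rescale by \eqref{e:scale}, with $\Theta=1$ and $\tau=\tau_j$. By \eqref{e:eps} we get an $h_j$-solution with values in $[0,1]$, to which Lemma \ref{l:step} applies. Its $(h_j^{1+\nu},h_j^\mu)$-minima correspond to $(h_{j+1},\tau_{j+1})$-minima of $u$. Therefore
\[
R_j\le R_{j+1}+C|\log h_j|^{-1/2}=R_{j+1}+C(1+\nu)^{-(j-1)/2}|\log h|^{-1/2}.
\]
By \eqref{e:engulf} and the uniform continuity of $u$ in $\cC(0,1)$, $R_j\to0$ as $j\to\infty$. We conclude by summing over $j$. The modulus of continuity of $u$ does not enter the resulting bound.
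\end{proof}

\begin{lemma}[improvement of oscillation]\label{l:osc}
There are universal constants $h,\lambda\in(0,1/4)$ such that every $h$-solution in $\cC(0,1)$ with $0\le u\le1$ satisfies
\[
\osc_{\lambda E_0\times[-\lambda,0]}u\le1-h/2 .
\]
\end{lemma}

\begin{proof}
Fix $h<\min(h_0,1/4)$ so that the bound in Proposition \ref{p:rise} is at most $1/4$. Let $\tau=1/(8K)$ and $r=h^\mu\tau^{1/p}/(2\sqrt{2K})$.

Suppose that $u(P)\le h$ at some point $P=(x,t)\in rE_0\times[-1/2,0]$. By \eqref{e:engulf}, $\cC(P,\tau)\subset\cC(0,1)$. Since $u\geq0$, the point $P$ is an $(h,\tau)$-minimum. After rescaling, Proposition \ref{p:rise} and \eqref{e:engulf} give $u(\cdot,t)\le h+1/4\le1/2$ in $x+2rE_0$, a set which contains $rE_0$. Thus, for each $t\in[-1/2,0]$, either $u(\cdot,t)>h$ in $rE_0$ or $u(\cdot,t)\le1/2$ in $rE_0$. In both cases
\begin{equation}\label{e:slice}
\osc_{rE_0}u(\cdot,t)\le1-h .
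\end{equation}

It remains to control the variation in time. Let $\psi(x)=r^{-2}\,x\cdot(a_0+I)^{-1}x$, which equals one on the boundary of $rE_0$. By \eqref{e:compare}, the quantities $|D\psi|$, $\tr(aD^2\psi)$ and $aD\psi\cdot D\psi$ are universally bounded in $rE_0$. So there is a universal $N$ such that $\psi+Nt$ is a strict classical supersolution of \eqref{e:sub} and $-\psi-Nt$ is a strict classical subsolution of \eqref{e:super}. Comparison in $rE_0\times[-\lambda,0]$ gives
\[
\min_{rE_0}u(\cdot,-\lambda)-\psi(x)-N\lambda\le u(x,t)\le\max_{rE_0}u(\cdot,-\lambda)+\psi(x)+N\lambda .
\]
By \eqref{e:slice}, the oscillation of $u$ in $\lambda E_0\times[-\lambda,0]$ is at most $1-h+2\lambda^2/r^2+2N\lambda$, provided $\lambda\le r$. This is at most $1-h/2$ for $\lambda$ small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Let $h$ and $\lambda$ be given by Lemma \ref{l:osc}, and choose $\vartheta\in(0,\kappa]$ with $\lambda^{2\vartheta}\geq1-h/2$. Fix $P_0=(x_0,t_0)\in B_{1/2}\times[1/2,1]$ and set
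\[
\tau_n=\lambda^{2n}\tau_0,\qquad\Theta_n=\lambda^{2n\vartheta},\qquad\ell_n=\Theta_n^{1/p'}\tau_n^{1/p},\qquad\cC_n=\cC(P_0,\tau_n,\Theta_n^{1/p'}).
\]
Since $a_{P_0}\le AI$, we can choose a universal $\tau_0$ so that $\cC_0\subset B_1\times(0,1]$ and $A\tau_0^\kappa\le h$.

We prove by induction that $\osc_{\cC_n}u\le\Theta_n$. This holds for $n=0$. If it holds for $n$, we rescale $u-\min_{\cC_n}u$ by \eqref{e:scale}, with parameters $\tau_n$ and $\Theta_n$. By \eqref{e:eps} and $A\tau_n^\kappa/\Theta_n\le h$, the result is an $h$-solution in $\cC(0,1)$ with values in $[0,1]$. Since $\tau_{n+1}=\lambda^2\tau_n$ and $\ell_{n+1}\le\lambda\ell_n$, the image of $\cC_{n+1}$ lies in $\lambda E_0\times[-\lambda,0]$. Lemma \ref{l:osc} then gives $\osc_{\cC_{n+1}}u\le(1-h/2)\Theta_n\le\Theta_{n+1}$.

The cylinder $\cC_n$ contains $\overline B_{\ell_n}(x_0)\times[t_0-\tau_n,t_0]$. Hence, for $t\le t_0$,
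\[
|u(x,t)-u(x_0,t_0)|\le C\big(|x-x_0|^\alpha+|t-t_0|^\vartheta\big),\qquad\alpha=\frac{\vartheta}{1/p+\vartheta/p'} .
\]
This is the assertion, since $\vartheta=\alpha/(p-\alpha(p-1))$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{t:1} and \ref{t:2}(i)]
Dividing $u$ by $\max(1,\osc u)$ only changes the constant $A$. So Theorem \ref{t:2}(i) follows from Theorem \ref{t:main}.

For Theorem \ref{t:1}, take $\cA=\{\sigma b\sigma^T:A^{-1}I\le b\le AI\}$. Then \eqref{e:sub} and \eqref{e:super} hold, after increasing $A$. Under \eqref{e:near} we have $|x-x'|\le C\sqrt\tau$. So the values $\sigma$ and $\sigma'$ at the two points satisfy $|\sigma-\sigma'|\le C\tau^{\theta/2}$, and
\begin{equation}\label{e:sigma}
|(\sigma')^T\xi|^2\le2|\sigma^T\xi|^2+2|\sigma-\sigma'|^2|\xi|^2\qquad\text{for all }\xi\in\R^d .
\end{equation}
The same holds with $\sigma$ and $\sigma'$ exchanged. Thus $\cA$ is slowly varying with exponent $\theta$, and Theorem \ref{t:2}(i) applies.
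\end{proof}

\section{Equations in one space dimension}\label{s:1d}

Here we prove the positive part of Theorem \ref{t:3}. Constants depend only on $p$ and $A$. For the estimate in space we keep only the following two consequences of the equation:
\begin{align}
\phi_t+\tfrac1A|\phi_x|^p&\le\eps&&\text{where $\phi$ touches $u$ from above and $\phi_{xx}\le0$},\label{e:1a}\\
\phi_t+A|\phi_x|^p&\geq-\eps&&\text{where $\phi$ touches $u$ from below and $\phi_{xx}\geq0$}.\label{e:1b}
\end{align}
They hold with $\eps=A$, and the scaling \eqref{e:scale} multiplies $\eps$ by $\tau/\Theta$.

We double the space variable and use a test function which is concave in each variable, an idea that goes back to Kruzhkov \cite{K}. For $N\geq16$ let
\[
\Phi_N(x,y)=N\big(|x-y|-\tfrac12|x-y|^2\big)+8y^2\quad\text{in }D=\{|y|\le\tfrac12,\ |x-y|\le\tfrac12\}.
\]
Then $\Phi_N\geq0$ in $D$ and $\Phi_N\geq2$ on $\partial D$. Away from the diagonal,
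\[
\partial_{xx}\Phi_N\le0,\qquad\partial_{yy}\Phi_N\le0,\qquad|\partial_x\Phi_N|\geq N/2,\qquad|\partial_y\Phi_N|\le2N .
\]

\begin{lemma}\label{l:double}
Let $u$ satisfy \eqref{e:1a} and \eqref{e:1b} with $\eps=1$ in $[-1,1]\times[t_1,0]$. Let $\Lambda>0$ and
\begin{equation}\label{e:b}
b>1+\Lambda+A\Lambda^{1-p}(2N)^p-A^{-1}(N/2)^p .
\end{equation}
Then the maximum of $u(x,t)-\Lambda u(y,t)-\Phi_N(x,y)-bt$ over $D\times[t_1,0]$ is attained at a point where $t=t_1$, or $(x,y)\in\partial D$, or $x=y$.
\end{lemma}

\begin{proof}
Suppose not. We first add $\iota/t$, with $\iota>0$ small, so that the maximum points also avoid $t=0$. We then replace $u(y,t)$ by $u(y,s)$ and subtract $j(t-s)^2$. For large $j$, the maximum is attained at an interior point with $x\neq y$. Freezing $(y,s)$ gives a test function for \eqref{e:1a}, and freezing $(x,t)$ gives one for \eqref{e:1b}. Their time derivatives $c_1$ and $c_2$ satisfy
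\[
c_1-\Lambda c_2\geq b,\qquad c_1+A^{-1}(N/2)^p\le1,\qquad c_2+A(2N/\Lambda)^p\geq-1 .
\]
This contradicts \eqref{e:b}.
\end{proof}

\begin{lemma}[improvement of oscillation]\label{l:osc1}
There are constants $T,c,\lambda\in(0,1)$ with the following property. Let $u$ satisfy \eqref{e:1a} and \eqref{e:1b} with $\eps=1$ in $[-1,1]\times[-T,0]$, and assume that $\osc_{[-1,1]}u(\cdot,t)\le1$ for every $t\in[-T,0]$. Then $\osc_{[-\lambda,\lambda]}u(\cdot,0)\le1-c$.
\end{lemma}

\begin{proof}
We begin with the choice of the constants. Take $\Lambda_1\geq1$ with $A\Lambda_1^{1-p}2^p\le A^{-1}2^{-p-1}$, and put $m=1/(4\Lambda_1)$ and $c=m/8$. Take $b_0\geq1$ which satisfies \eqref{e:b} for $N=16$ and for both $\Lambda=1/2$ and $\Lambda=2$, and put $T=m/(4b_0)$. Take $N_1\geq16$ so large that \eqref{e:b} holds with $\Lambda=\Lambda_1$, $N=N_1$ and $b=-2/T$. Finally, take $\lambda\le1/4$ so that $\Phi_{16}\le\Phi_{N_1}\le m/16$ in $[-\lambda,\lambda]^2$.

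Suppose that the conclusion fails. After adding a constant to $u$, there are points $x_\pm\in[-\lambda,\lambda]$ with
\begin{equation}\label{e:contra}
u(x_-,0)=m,\qquad u(x_+,0)>1+7m/8 .
\end{equation}
Then $0<u(\cdot,0)<1+2m$ in $[-1,1]$. Let $t_1\in[-T,0)$ be the smallest time such that $0\le u\le1+2m$ in $[-1,1]\times[t_1,0]$. In this rectangle $u\le2$. So $u(x,t)-\Lambda u(y,t)-\Phi_N(x,y)$ is at most $0$ on $\partial D$, and at most $2(1-\Lambda)^+$ on the diagonal. We apply Lemma \ref{l:double} and evaluate at $(x_+,x_-,0)$. There are three cases.

If $t_1=-T$, we use $\Lambda_1$, $N_1$ and $b=-2/T$. The maximum in Lemma \ref{l:double} is then nonpositive, so $u(x_+,0)\le\Lambda_1m+m/16<1$.

If $u(\cdot,t_1)$ takes the value $0$, then $u(\cdot,t_1)\le1$. We use $\Lambda=1/2$, $N=16$ and $b=b_0$. The maximum is at most $1+m/4$, so $u(x_+,0)\le1+m/4+m/2+m/16$.

In the remaining case $u(\cdot,t_1)$ takes the value $1+2m$, so that $u(\cdot,t_1)\geq2m$. We use $\Lambda=2$, $N=16$ and $b=b_0$. The maximum is at most $1-2m+m/4$, so $u(x_+,0)\le1+m/4+m/16$.

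Each case contradicts \eqref{e:contra}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:3} for $d=1$]
Changing $A$, we may assume that $\osc u\le1$. Choose $\alpha\in(0,1/2]$ with $\lambda^\alpha\geq1-c$, and let
\[
r_n=\lambda^nr_0,\qquad\Theta_n=\lambda^{n\alpha},\qquad\tau_n=r_n^p\Theta_n^{1-p},\qquad t_n=\tfrac18+T\sum_{j<n}\tau_j .
\]
We take $r_0\le1/8$ so small that $t_n\le1/4$ and $A\tau_n/\Theta_n=A(r_n/\Theta_n)^p\le1$ for all $n$. Let $|x_0|\le3/4$. By induction, using \eqref{e:scale} and Lemma \ref{l:osc1},
\[
\osc_{[x_0-r_n,x_0+r_n]}u(\cdot,t)\le\Theta_n\qquad\text{for all }t\in[t_n,1].
\]
Thus $u(\cdot,t)$ is bounded in $C^\alpha([-3/4,3/4])$ for $t\geq1/4$.

Now let $|x_0|\le1/2$, $s\geq1/2$ and $r\le1/4$. Returning to the full equation, we compare $u$ in $[x_0-r,x_0+r]\times[s,1]$ with the barriers
\[
u(x_0,s)\pm\big(Cr^\alpha+r^{-2}|x-x_0|^2+Cr^{-2}(t-s)\big).
\]
They are strict super- and subsolutions for $C$ large, because $p\le2$. We get $|u(x_0,t)-u(x_0,s)|\le C(r^\alpha+r^{-2}(t-s))$. Optimizing in $r$ gives H\"older continuity in time, with exponent $\alpha/(2+\alpha)$.
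\end{proof}

\section{Counterexamples}\label{s:ex}

\subsection{The critical exponent}

The next proposition proves Theorem \ref{t:2}(ii). It also proves the negative part of Theorem \ref{t:3}, since $|\sigma|^2m^-(X)\le X\sigma\cdot\sigma\le|\sigma|^2m^+(X)$ for any vector $\sigma$.

\begin{prop}\label{p:critical}
Let $1<p\le2$ and $d\geq2$. For each $\delta\in(0,1/2)$ there are a $C^2$ function $0\le u\le1$ and a Lipschitz vector field $\sigma$ in $B_1$ such that $a=\sigma\otimes\sigma$ satisfies
\[
-\tr(aD^2u)+|Du|^p=0,\qquad u(0)=1,\qquad u(\delta e_2)=0 .
\]
Moreover $a$ is bounded and slowly varying with exponent $2/p-1$, with constants independent of $\delta$.
\end{prop}

\begin{proof}
All functions will depend on $x_1$ and $x_2$ only. Let $N=p'\geq2$ and $n=1+2/(p-1)\geq3$. Put
\[
\rho=(x_1^2+\delta^2)^{1/2},\qquad\omega=x_1/\rho,\qquad c=x_2/\rho,\qquad s=|c|^N,
\]
and define $u=\phi(c)=(1-s)_+^n$. This function is $C^2$ and takes the stated values. Let $e=e_1+(1+1/N)c\,\omega\,e_2$. Differentiating $x_2=c\rho$ twice along a straight line of direction $e$, we find
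\[
Dc\cdot e=\frac{c\,\omega}{N\rho},\qquad D^2c\,e\cdot e=-\frac c{\rho^2}\Big(\frac{2\omega^2}N+1-\omega^2\Big).
\]
For $|c|<1$ we have $c\phi'=-nNs(1-s)^{n-1}$ and
\[
c^2\phi''=(N-1)c\phi'+n(n-1)N^2s^2(1-s)^{n-2}.
\]
Therefore $\rho^2D^2u\,e\cdot e=nNs(1-s)^{n-2}F$, where
\[
F=(1-s)\Big(1-\omega^2+\frac{N+1}{N^2}\omega^2\Big)+\frac{n-1}Ns\,\omega^2\geq\frac{1-s}N .
\]
On the other hand, since $(N-1)p=N$ and $(n-1)p=n+1$,
\[
\rho^p|Du|^p=(nN)^p\,s\,(1-s)^{n+1}(1+c^2\omega^2)^{p/2}.
\]
So the equation holds with $\sigma=\rho^{1-p/2}\chi\,e$, where $\chi=0$ for $|c|\geq1$ and
\[
\chi=(nN)^{\frac{p-1}2}(1+c^2\omega^2)^{p/4}(1-s)^{3/2}F^{-1/2}\qquad\text{for }|c|<1 .
\]

The lower bound on $F$ shows that $\chi e$ is a Lipschitz function of $(c,\omega)\in\R\times[-1,1]$. On its support, $\rho$ is comparable with $r=(x_1^2+x_2^2+\delta^2)^{1/2}$. Hence, uniformly in $\delta$,
\begin{equation}\label{e:sigmabounds}
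|\sigma|\le Cr^{1-p/2},\qquad|D\sigma|\le Cr^{-p/2}.
\end{equation}
Let $x$ and $x'$ satisfy \eqref{e:near}, and let $r=r(x)$. Then $|x'-x|\le C\sqrt\tau\,r^{1-p/2}+\tau^{1/p}$. Fix a large constant $M$. If $r\le M\tau^{1/p}$, then also $r(x')\le C\tau^{1/p}$, and both $|\sigma(x)|$ and $|\sigma(x')|$ are at most $C\tau^{1/p-1/2}$. If $r>M\tau^{1/p}$, then $|x'-x|\le r/2$ and
\[
|\sigma(x')-\sigma(x)|\le C\big(\sqrt\tau\,r^{1-p}+\tau^{1/p}r^{-p/2}\big)\le C\tau^{1/p-1/2}.
\]
In both cases \eqref{e:sigma} yields \eqref{e:slow} with $\gamma=2/p-1$.
\end{proof}

By \eqref{e:sigmabounds}, these fields $\sigma$ are bounded in $C^{1-p/2}$. So Theorem \ref{t:1} is false for $\theta\le1-p/2$ when $d\geq2$, and its threshold is optimal for $p=2$. For $p<2$, we have not determined whether Theorem \ref{t:1} holds in the range $1-p/2<\theta\le2/p-1$.

\subsection{Unbounded right-hand side}

For $p>2$, the H\"older estimate of \cite{CS} allows a right-hand side $f\in L^m$, bounded from below, provided that the diffusion matrix is $C^1$ in $x$ and $m>1+d/p$. Our last example shows that this regularity cannot be lowered on the H\"older scale. In particular the diffusion cannot be replaced by $Am^+(D^2u)$.

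\begin{prop}\label{p:Lm}
Let $p>1$, $d\geq1$, $1\le m<\infty$ and $0<\beta<1$. The smooth solutions of
\[
u_t-B(x)\Delta u+|Du|^p=f(x,t)\qquad\text{in }B_1\times(0,1]
\]
with $|u|\le2$, $B\geq0$, $\|B\|_{C^\beta}\le1$, $f\geq-1$ and $\|f\|_{L^m}\le1$ have no common modulus of continuity in $B_{1/2}\times[1/2,1]$.
\end{prop}

\begin{proof}
Let $g(t)$ be any smooth nondecreasing function with values in $[0,1]$. Let $\chi:\R\to[0,1]$ be smooth, $1$-periodic and zero on some interval. Then there is a smooth periodic function $\Psi$ with $\Psi''=1$ on the support of $\chi$. Fix $b\in(\beta,1)$ and set
\[
B(x)=\ell^b\chi(x_1/\ell),\qquad u(x,t)=g(t)+g'(t)\,\ell^{2-b}\Psi(x_1/\ell).
\]
The equation holds with
\[
f=g'(t)\big(1-\chi(x_1/\ell)\big)+g''(t)\,\ell^{2-b}\Psi(x_1/\ell)+\big|g'(t)\,\ell^{1-b}\Psi'(x_1/\ell)\big|^p .
\]
The first term is nonnegative. We choose $\chi$ so close to one in $L^m(0,1)$ that this term has $L^m$ norm at most $1/2$ for all $\ell\le1$. As $\ell\to0$, the other two terms tend to zero uniformly, $\|B\|_{C^\beta}\to0$, and $u\to g$ uniformly. Since $g$ can pass from $0$ to $1$ in an arbitrarily short time, the proposition follows.
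\end{proof}

\end{document}
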